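# The Thurston norm of every compact orientable 3-manifold via second-order Fox calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedl, Schreve and Tillmann computed the Thurston norm of an irreducible 3-manifold from the Fox derivatives of a presentation with two generators and one relator. Later extensions allow other presentations, but require empty or toroidal boundary. We introduce a bordered Hessian built from first- and second-order Fox derivatives. We prove that it computes the Thurston norm of every compact orientable 3-manifold from every finite presentation of its fundamental group. No peripheral information is used.

## 1. Introduction

All 3-manifolds are compact, connected and orientable, with arbitrary boundary. For $\phi\in H^1(N;\mathbb Z)$, the Thurston norm $\|\phi\|_N$ is the minimum of $\chi_-(S)=\sum\max\{0,-\chi(S_i)\}$ over properly embedded surfaces $S$ dual to $\phi$, where the $S_i$ are the components of $S$. There is a unique symmetric polytope $\mathcal M_N\subset H_1(N;\mathbb R)$ whose width in each direction $\phi$ is $\|\phi\|_N$ [Th].

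### 1.1 Previous results

Friedl, Schreve and Tillmann [FST, Theorem 1.2] considered irreducible $N$ with $\pi_1N=\langle x,y\mid r\rangle$. They proved that $\mathcal M_N$, with its fibered vertices marked, is the Friedl–Tillmann polytope, which is read off from a Fox derivative of $r$. Their hypothesis forces $\partial N$ to consist of one or two tori.

The strongest related results I know are the following.

* For irreducible $N$ with empty or toroidal boundary, twisted Alexander invariants detect the norm (Friedl–Vidussi [FV], Friedl–Nagel [FN]). Friedl and Lück identified the norm with an $L^2$-Euler characteristic and the polytope with the $L^2$-torsion polytope [FL1, FL2].
* Henneke and Kielak [HK] proved that the Friedl–Tillmann polytope is an invariant of two-generator one-relator groups, and that it computes splitting complexity in the torsion-free case.
* Jaikin-Zapirain, Kudlinska and Sánchez-Peralta [JKS] constructed a Thurston norm and polytope for finitely generated torsion-free groups that satisfy the strong Atiyah conjecture and have $b_1^{(2)}=0$.

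All of these need a vanishing first $L^2$-Betti number, or the corresponding acyclicity for twisted coefficients. This fails when $N$ is aspherical and has a boundary component of genus at least two. Every twisted Alexander module of such an $N$ has positive rank. One can still use the torsion submodule, as Harvey does [Ha], but its $L^2$ version does not give the norm (Section 7). One can also double $N$, but that requires the peripheral structure, which $\pi_1N$ does not determine.

We remove the hypotheses on the boundary, on irreducibility and on the presentation.

### 1.2 The Fox Hessian

Let $G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$. Write a word as $y_1\cdots y_\ell$ with $y_p=x_{i(p)}^{\varepsilon_p}$ and $\varepsilon_p=\pm1$. Put $g_p=y_1\cdots y_{p-1}$ if $\varepsilon_p=1$, and $g_p=y_1\cdots y_p$ if $\varepsilon_p=-1$. Let $r_j(i)$ be the set of positions of $x_i^{\pm1}$ in $r_j$. The Fox Jacobian and its adjoint are
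$$J_{ji}=\sum_{p\in r_j(i)}\varepsilon_pg_p,\qquad J^*_{ij}=\sum_{p\in r_j(i)}\varepsilon_pg_p^{-1}.$$
Introduce noncommuting *multipliers* $z_1,\dots,z_m$, subject to
$$\sum_j\sum_{p\in r_j(i)}\varepsilon_p\,g_p^{-1}z_jg_p=0\qquad(1\le i\le n).\tag{1}$$
The *Fox Hessian* is the square matrix of size $n+m$
$$\mathcal H=\begin{pmatrix}h&-J^*\\ J&0\end{pmatrix},\qquad h_{ii'}=\sum_j\sum_{p\in r_j(i)}\sum_{q\in r_j(i')}\operatorname{sgn}(q-p)\,\varepsilon_p\varepsilon_q\,g_p^{-1}z_jg_q .$$
Let $\mathcal H_i$ be obtained by deleting the row and column of $x_i$.

A *datum of rank $k$* over a skew field $K$ consists of representations $\rho,\sigma\colon G\to GL_k(K)$ and matrices $z_j\in M_k(K)$ satisfying (1). Here each factor written $g_p^{-1}$ is evaluated by $\sigma$, and each factor written $g_p$ or $g_q$ is evaluated by $\rho$. Given $\phi\colon G\to\mathbb Z$, evaluate instead by $\sigma t^\phi$ and $\rho t^\phi$. This gives a matrix $\mathcal H^\phi$ over $\Lambda=K[t^{\pm1}]$, where $t$ is central.

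When $G=\pi_1N$ there is a *universal datum*. Let $\bar G$ be the quotient of $G$ by the normal closure of its torsion elements. By the prime decomposition, $\bar G$ is a torsion-free 3-manifold group. Let $D=D(\bar G)$ be its Linnell skew field. Let $T$ be the $\mathbb Q$-algebra obtained from $D$ by freely adjoining $z_1,\dots,z_m$, subject to (1). The ring $T$ has a universal skew field of fractions $U$ (Section 2). The universal datum has rank one over $U$, and $\rho=\sigma$ is the natural map.

### 1.3 Results

**Theorem A.** *Let $N$ be any compact connected orientable 3-manifold, and take any finite presentation of $\pi_1N$. For the universal datum and every $\phi\in H^1(N;\mathbb Z)$,*
$$\|\phi\|_N=\tfrac12\dim_U\operatorname{Tors}\operatorname{coker}\mathcal H^\phi .$$

Say that $N$ satisfies **(I)** if it is irreducible, is not a ball, and has non-empty incompressible boundary. Then $N$ collapses to an aspherical 2-complex, so $G$ has a presentation whose 2-complex is aspherical. Since $G$ is torsion-free, every one-relator presentation of $G$ has this property [Ly].

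Put $B=H_1(N;\mathbb Z)/\text{torsion}$. Twisting the universal datum by $G\to B$, instead of by $t^\phi$, gives a matrix $\mathcal H^B$ over the Ore domain $U[B]$. Write $\mathcal P(f)$ for the Newton polytope of $f\in U[B]$. All determinants are Dieudonné determinants.

**Theorem B.** *Let $N$ satisfy (I). Take an aspherical presentation of $\pi_1N$ and a generator $x_i$ that is non-zero in $B$. Then $\mathcal H_i^B$ is nonsingular. If $f_1f_2^{-1}$ represents its determinant, then*
$$\mathcal P(f_1)=\mathcal P(f_2)+2\mathcal M_N+[-x_i,x_i].$$

For $\langle x,y\mid r\rangle$, the determinant of $\mathcal H_x$ is $\pm r_y^*r_y$, where $r_y=\partial r/\partial y$. The block $h$ drops out, and Theorem B becomes the formula for the norm in [FST]. Theorem B thus extends that formula to one-relator presentations with any number of generators. There are no markings to determine in the new cases, since a manifold with a boundary component of genus at least two does not fiber.

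There is also a version using only complex matrices. The degree of a Laurent polynomial is its highest exponent minus its lowest.

**Theorem C.** *Let $N$ satisfy (I), take an aspherical presentation, and suppose $\phi(x_i)\neq0$. Every complex datum of rank $k$ with $\det\mathcal H_i^\phi\ne0$ satisfies*
$$\deg\det\mathcal H_i^\phi\le 2k\big(\|\phi\|_N+|\phi(x_i)|\big).$$
*If $\|\phi\|_N>0$, equality holds for some datum in which $\rho$ and $\sigma$ have finite image.*

A *splitting dual to $\phi$* is a decomposition of $G$ as a finite oriented graph of groups, with finitely generated edge groups $G_e$, such that $\phi$ counts edge crossings with sign.

**Corollary D.**

1. *Every isomorphism between fundamental groups of compact orientable 3-manifolds preserves the Thurston norm.*
2. *If $\pi_1N$ is torsion-free, then $\|\phi\|_N$ is the minimum of $\sum_e b_1^{(2)}(G_e)$ over all splittings dual to $\phi$.*

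**Corollary E.** *Let $N,N'$ satisfy (I), and let $\phi,\phi'$ be primitive classes on them. Suppose an isomorphism $\widehat{\pi_1N}\to\widehat{\pi_1N'}$ of profinite completions carries $\ker\widehat\phi$ onto $\ker\widehat{\phi'}$. Then $\|\phi\|_N=\|\phi'\|_{N'}$.*

For irreducible manifolds with empty or toroidal boundary, versions of these corollaries are in [FN, Corollary 1.4], [JKS] and [BF].

### 1.4 Method

Equation (1) says that $z$ is a twisted 2-cycle, and $\mathcal H$ is the middle differential of the mapping cone of cap product with $z$. For every $z$, a Mayer–Vietoris argument bounds the size of this cone by the Thurston norm. For a particular $z$ carried by $\partial N$, the cone is the chain complex of the double of $N$, and the bound is attained. The universal $z$ specializes to this one, so we never need to locate the boundary.

The cone is modeled on Ranicki's algebraic boundary construction [Ra]. Second-order Fox formulas for products go back to Trotter [Tr]. The ring $T$ is analogous to the Jacobi algebras in Keller's Calabi–Yau completions [Ke]. Section 4 adapts the usual Mayer–Vietoris bound for Alexander modules [Ha, FK].

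## 2. Background

Besides classical 3-manifold topology, Theorems A–C use four results.

**(Q1)** [KL], building on [Li]. If $\Gamma$ is a torsion-free 3-manifold group, the division closure $D(\Gamma)$ of $\mathbb Q\Gamma$ in the algebra of affiliated operators is a skew field.

We use its standard properties. It has an involution extending $g\mapsto g^{-1}$, and automorphisms of $\Gamma$ extend to it. For $\Gamma_0\le\Gamma$, the ring $D(\Gamma_0)$ is a skew subfield, and $b_i^{(2)}(\Gamma_0)=\dim H_i(\Gamma_0;D(\Gamma_0))$.

**(Q2)** [Co, §§2.6, 7.5]. The tensor ring of a bimodule over a skew field is a free ideal ring. It therefore has a universal skew field of fractions, obtained by inverting all full matrices. The rank of a matrix over this skew field is at least its rank under any homomorphism to a skew field.

The relations (1) are linear in the $z_j$, so $T$ is the tensor ring of a $D$-bimodule. This defines $U$.

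**(Q3)** [FL1, Theorem 0.2 and §2.2]. Let $W$ be a closed irreducible 3-manifold and let $\psi\colon\pi_1W\to\mathbb Z$ be onto. Then the $L^2$-Betti numbers of $\ker\psi$ are finite, and $\sum_i(-1)^{i+1}b_i^{(2)}(\ker\psi)=\|\psi\|_W$.

**(Q4)** [FN, Theorem 1.3], extending [FV]. Let $W$ be closed and irreducible, with $\|\psi\|_W>0$. Over $K=\mathbb C$, and also over some finite field $K$, there is a representation $\alpha\colon\pi_1W\to GL_k(K)$ with finite image for which the homology twisted by $\alpha t^\psi$ is finite-dimensional and
$$\sum_i(-1)^{i+1}\dim_KH_i(W;\Lambda^k)=k\|\psi\|_W.$$
The left side is the degree of the twisted Reidemeister torsion.

### Linear algebra

Modules are left modules, and matrices act on row vectors. The ring $\Lambda=K[t^{\pm1}]$ is a Euclidean domain. The degree extends to a homomorphism $K(t)^\times\to\mathbb Z$, so it is defined on Dieudonné determinants.

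**Lemma 1.**

(a) *If $A$ is a nonsingular square matrix over $\Lambda$, then $\dim_K\operatorname{coker}A=\deg\det A$.*

(b) *If $A_0,A_1$ are matrices over $K$ with $s$ rows, then $\dim_K\operatorname{Tors}\operatorname{coker}(A_0+tA_1)\le s$.*

(c) *Let $A$ be a square matrix over $T[t^{\pm1}]$, and let $\beta\colon T\to K$ be a homomorphism to a skew field. If $\beta(A)$ is nonsingular, then $A$ is nonsingular over $U[t^{\pm1}]$, and $\deg\det A\ge\deg\det\beta(A)$.*

*Proof.* For (a), triangularize by the Euclidean algorithm.

For an $r\times r$ matrix $A$ with polynomial entries, put
$$\nu(A)=\sup_l\ \dim_K\operatorname{coker}\big(A\text{ over }K[t]/(t^l)\big).$$
Diagonalize over $K[[t]]$. This shows that $\nu(A)$ is finite exactly when $A$ is nonsingular, and that it is then the order of $\det A$ at $t=0$. If $A$ is nonsingular and all its exponents lie in $[0,e]$, it follows that
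$$\deg\det A=re-\nu(A)-\nu\big(t^eA(t^{-1})\big).\tag{2}$$

For (c), multiply by a power of $t$ to make the entries polynomial. Each dimension in the definition of $\nu$ is then the corank of a matrix with entries in $T$. By (Q2), it is no larger over $U$ than over $K$. Now apply (2).

For (b), let $r\le s$ be the rank of $A_0+tA_1$. Let $L$ be its row module, and let $\bar L$ be the saturation of $L$. The torsion of the cokernel is $\bar L/L$. Let $L'\subset L$ be spanned by $r$ independent rows. Projection to $r$ suitable coordinates is injective on $\bar L$. It embeds $\bar L/L'$ in the cokernel of a nonsingular $r\times r$ submatrix. By (a) and (2), that cokernel has dimension at most $r$. ∎

## 3. The complex behind the Hessian

Let $Y$ be a connected CW complex with fundamental group $G$. Fix $\rho,\sigma\colon G\to GL_k(K)$ and $\phi$. Write $V_\rho,V_\sigma$ for the corresponding local systems with fiber $K^k$. Put
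$$R=\operatorname{Hom}_K(V_\sigma,V_\rho)=M_k(K),\qquad a\cdot g=\sigma(g)^{-1}a\rho(g).$$
Let $C_*$ be the chains of $Y$ twisted by $\rho t^\phi$, and let $C^*$ be the cochains twisted by $\sigma t^\phi$. Thus a cochain is a $\Lambda^k$-valued function on chains of the universal cover with $\xi(gc)=\xi(c)\sigma(g)^{-1}t^{-\phi(g)}$.

Choose an equivariant diagonal approximation $\Delta c=\sum c'\otimes c''$. For $a\in R$, set $\xi\cap(a\otimes c)=\sum\xi(c')a\otimes c''$. For $\xi\in C^p$ and a chain $w$ with coefficients in $R$,
$$\partial(\xi\cap w)=(-1)^p(\xi\cap\partial w-\delta\xi\cap w).\tag{3}$$

Given a cycle $z\in C_2(Y;R)$, define a complex $E=E(Y)$ by
$$E_i=C_i\oplus C^{3-i},\qquad d(c,\xi)=\big(\partial c+(-1)^p\,\xi\cap z,\ (-1)^{p+1}\delta\xi\big),\quad p=3-i.$$
This is the mapping cone of cap product with $z$. It has a long exact sequence
$$\cdots\to H^{2-i}(C^*)\xrightarrow{\ \pm\cap z\ }H_i(C_*)\to H_i(E)\to H^{3-i}(C^*)\to\cdots.\tag{4}$$
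Put $\lambda(E)=\dim_K\operatorname{Tors}H_1(E)$. Call $E$ *torsion* if $H_*(E)$ is finite-dimensional over $K$, and in that case put
$$\deg E=\sum_i(-1)^{i+1}\dim_KH_i(E).$$

**Lemma 2.** *We have $\operatorname{Tors}H_1(E)=\operatorname{Tors}\operatorname{coker}(d\colon E_2\to E_1)$. Up to isomorphism, this module depends only on $\rho,\sigma,\phi$ and the class of $z$ in $H_2(G;R)$. For aspherical $Y$, the same is true of all of $H_*(E)$.*

*Proof.* Suppose $Y$ is aspherical. Free resolutions, comparison maps and diagonal approximations are unique up to chain homotopy. By (3), homologous cycles give homotopic cap products. So the homotopy type of the cone depends only on the stated information.

In general there is an exact sequence $0\to H_1(E)\to\operatorname{coker}d\to E_0$. Since $E_0$ is torsion-free, the first two modules have the same torsion. The map $E_2\to E_1$ involves only the 2-skeleton. We may therefore replace $Y$ by a $K(G,1)$ with the same 2-skeleton, extending $\Delta$. ∎

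Every class in $H_2(G;R)$ is represented by a cycle in $Y$. We therefore also call a triple $(\rho,\sigma,z)$ with $z\in H_2(G;R)$ a datum.

Let $X$ be the presentation complex. Choose the usual lifts $v,e_i,c_j$ of its cells, so that $\partial e_i=(x_i-1)v$ and $\partial c_j=\sum_iJ_{ji}e_i$. Equation (1) says exactly that $z=\sum z_j\otimes c_j$ is a cycle.

**Lemma 3.** *Suppose $K$ has characteristic zero.*

(a) $\dim_K\operatorname{Tors}\operatorname{coker}\mathcal H^\phi=\lambda(E(X))$.

(b) *Suppose $\phi(x_i)\ne0$. Then $\mathcal H_i^\phi$ is nonsingular if and only if $E(X)$ is torsion. In that case*
$$\deg\det\mathcal H_i^\phi=\deg E(X)+2k|\phi(x_i)|.$$

*Proof.* For a word $w$, put $a_p=\varepsilon_pg_pe_{i(p)}$ and
$$[w]=\sum_pa_p,\qquad Q(w)=\sum_{p<q}a_p\otimes a_q+\sum_{\varepsilon_p=-1}a_p\otimes a_p.$$
Set $\Delta v=v\otimes v$ and $\Delta e_i=v\otimes e_i+e_i\otimes x_iv$. Then
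$$\Delta[w]=v\otimes[w]+[w]\otimes wv+\partial Q(w).$$
This is a direct check for $w=x_i^{\pm1}$. It follows in general by induction from $Q(uw)=Q(u)+uQ(w)+[u]\otimes u[w]$. Since $\partial c_j=[r_j]$, the formula
$$\Delta c_j=v\otimes c_j+c_j\otimes v+Q(r_j)$$
completes $\Delta$ to a diagonal approximation.

Form a matrix $h^0$ by letting each term $ge_i\otimes g'e_{i'}$ of $Q(r_j)$ contribute $g^{-1}z_jg'$ in position $(i,i')$. After evaluation, the map $d\colon C^1\oplus C_2\to C_1\oplus C^2$ has matrix
$$\begin{pmatrix}-h^0&J^*\\ J&0\end{pmatrix}.$$
Now
$$2Q(w)-[w]\otimes[w]=\sum_{p,q}\operatorname{sgn}(q-p)\,a_p\otimes a_q-\sum_p\varepsilon_p\,a_p\otimes a_p.$$
By (1), the total contribution of the last sum over all relators is zero. Hence $2h^0=h+J^*ZJ$, where $Z=\operatorname{diag}(z_j)$.

Add $\frac12J^*Z$ times the second block row to the first. Then multiply the first block row by $-2$ and the second block column by $\frac12$. The result is $\mathcal H^\phi$, so Lemma 2 gives (a). The same operations apply after deleting the row and column of $x_i$.

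For (b), consider two pieces of $E(X)$. The chains on $e_i$ and $v$ form a subcomplex in degrees $1,0$. The cochains on $v$ and $e_i$ form a quotient complex in degrees $3,2$. Their differentials are
$$\rho(x_i)t^{\phi(x_i)}-1\qquad\text{and}\qquad 1-\sigma(x_i)^{-1}t^{-\phi(x_i)}.$$
Both are injective, with cokernels of dimension $k|\phi(x_i)|$ in even degree. The remaining subquotient lies in degrees $2,1$, and its differential is equivalent to $\mathcal H_i^\phi$. Additivity of the Euler characteristic and Lemma 1(a) give (b). ∎

We will use the following observation twice:

> (†) If $k=1$ and some $g\in\ker\phi$ has $\rho(g)\neq1$ and $\sigma(g)\ne1$, then $C_1\to C_0$ is onto and $C^0\to C^1$ is split injective.

To see this, evaluate on a loop representing $g$. The elements $\rho(g)-1$ and $\sigma(g)^{-1}-1$ are units of $\Lambda$.

## 4. Upper bounds

**Proposition 4.** *Take any datum of rank $k$ over any skew field.*

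(a) *Let $Y=M\cup(S\times[0,1])$ be a finite connected simplicial complex, where the two subcomplexes meet in $S\times\{0,1\}$. Let $\phi$ count crossings of $S\times[0,1]$. Then*
$$\lambda(E(Y))\le\dim_KH_1(S;V_\rho)+\dim_KH^1(S;V_\sigma).$$

(b) *If $N$ satisfies (I), $\phi\neq0$ and $E(N)$ is torsion, then $\deg E(N)\le2k\|\phi\|_N$.*

*Proof.* (a) Use the Alexander–Whitney diagonal. Let $\widehat Y\to Y$ be the $\mathbb Z$-cover defined by $\phi$, which may be disconnected. Then
$$C_*=C_*(\widehat Y;V_\rho),\qquad C^*=C^*_c(\widehat Y;V_\sigma),$$
with $t$ acting as a deck transformation. The differential of $E(Y)$ uses the locally finite lift of $z$.

The cover is a union of copies $M_l$ of $M$ and $P_l$ of $S\times[0,1]$, where $P_l$ joins $M_l$ to $M_{l+1}$. Put $Z_l=P_{l-1}\cup M_l\cup P_l$. For $O=P_l$ or $Z_l$, let $\partial O$ denote the two outer copies of $S$. Define
$$E(O)_i=C_i(O;V_\rho)\oplus C^{3-i}(O,\partial O;V_\sigma),$$
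and extend cochains by zero.

A simplex with a face in $O$ but not in $\partial O$ itself lies in $O$. So $E(O)$ is closed under coboundary and cap product, and is a $K$-subcomplex of $E(Y)$.

The complexes $E(Z_l)$ span $E(Y)$. Consecutive ones meet in $E(P_l)$, and non-consecutive ones have disjoint supports. With $P=P_0$ and $Z=Z_0$, we obtain an exact sequence
$$0\to E(P)[t^{\pm1}]\xrightarrow{\ a-tb\ }E(Z)[t^{\pm1}]\to E(Y)\to0.\tag{5}$$
Here $a,b$ are induced by the two copies of $P$ in $Z$. Write $a_i,b_i$ for the induced maps on $H_i$.

The module $H_0(E(P))[t^{\pm1}]$ is free. Hence $\operatorname{Tors}H_1(E(Y))=\operatorname{Tors}\operatorname{coker}(a_1-tb_1)$, and Lemma 1(b) gives
$$\lambda(E(Y))\le\dim H_1(E(P)).\tag{6}$$
Since $H^{3-i}(P,\partial P)=H^{2-i}(S)$, there is a long exact sequence
$$\cdots\to H_i(S;V_\rho)\to H_i(E(P))\to H^{2-i}(S;V_\sigma)\to\cdots.\tag{7}$$
Together these prove (a).

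(b) Choose a norm-minimizing surface $S$ with the fewest components. Then no non-empty union of its components is null-homologous. In particular, by (I), it has no sphere or disc components, so $-\chi(S)=\|\phi\|_N$.

Write $N=M\cup(S\times[0,1])$. Each component of $M$ meets both $S\times0$ and $S\times1$. Otherwise its frontier would be a null-homologous union of components of $S$.

Since $E(N)$ is torsion, the connecting maps of (5) vanish. So each $a_i-tb_i$ is injective, with torsion cokernel $H_i(E(N))$. In particular,
$$\dim H_i(E(P))=\dim H_i(E(Z)).\tag{8}$$

The closure of $Z\setminus P$ is homeomorphic to $M$. Call its two copies of $S$ by the names $S'$ and $S''$, with $S'$ adjacent to $P$. The complex $E(Z)/E(P)$ has subcomplex $C_*(M,S';V_\rho)$ and quotient $C^{3-*}(M,S'';V_\sigma)$. Every component of the 3-manifold $M$ meets both $S'$ and $S''$. Hence these two complexes have homology only in degrees $1$ and $2$.

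It follows that $a_0$ is onto and $a_2$ is injective. By (8), both are isomorphisms. The same argument applies to $b$. Therefore
$$\dim H_i(E(N))=\dim H_i(E(P))\qquad(i=0,2).$$
By (7) and (8), both $E(P)$ and $E(N)$ have no homology outside degrees $0,1,2$. Using (6) in degree one, and then (7), we get
$$\deg E(N)\le-\chi(E(P))=-2k\chi(S)=2k\|\phi\|_N.\qquad∎$$

## 5. The double

Let $N$ satisfy (I). Let $W$ be its double, with inclusions $\iota_1,\iota_2\colon N\to W$ and a base point on $\partial N$. The closed manifold $W$ is irreducible, because it is a union of irreducible manifolds along an incompressible surface. The folding map $W\to N$ shows that $\iota_1$ is $\pi_1$-injective. Let $\psi$ be the pullback of $\phi$ under the folding map.

**Lemma 5.** $\|\psi\|_W\ge2\|\phi\|_N$.

*Proof.* This is the standard innermost-disc argument. Choose a norm-minimizing surface $F$ dual to $\psi$ that meets $\partial N$ transversely in the fewest circles. Discard its sphere components, which are null-homologous.

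Suppose one of the two halves of $F$ has a disc component. Its boundary bounds a disc in $\partial N$. Surgery on $F$ along an innermost such disc removes a circle. It does not change the homology class or increase $\chi_-$, which is a contradiction.

So neither half contains discs or spheres. Both halves are dual to $\phi$, and their Euler characteristics add up to $\chi(F)$. ∎

**Proposition 6.** *Let $\alpha\colon\pi_1W\to GL_k(K)$ be a representation, and put $\rho=\alpha\iota_{1*}$ and $\sigma=\alpha\iota_{2*}$. There is $z\in H_2(N;R)$ such that*
$$H_*(E(N))\cong H_*(W;\Lambda^k),$$
*where the right side is twisted by $\alpha t^\psi$.*

*Proof.* The maps $\iota_1,\iota_2$ agree on $\partial N$. So the local systems $V_\sigma=\iota_2^*V_\alpha$ and $V_\rho=\iota_1^*V_\alpha$ are identified over $\partial N$. This identification is a flat section $\theta$ of $R|_{\partial N}$.

Triangulate $N$, double the triangulation, and let $\mu$ be a fundamental chain of $N$. Let $z$ be the cycle $\partial\mu$ with coefficient $\theta$. Because $\psi$ is pulled back from $N$, the same $\theta$ identifies the two local systems after twisting by $t$. Define
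$$\Psi\colon E(N)\to C_*(W;\Lambda^k),\qquad\Psi(c,\xi)=\iota_{1*}c+\iota_{2*}(\xi\cap\mu).$$
We have $\iota_{2*}(\xi\cap\partial\mu)=\iota_{1*}(\xi\cap z)$. So the boundary formula (3) shows that $\Psi$ is a chain map.

It maps the subcomplex $C_*$ isomorphically onto the chains of $\iota_1N$. On the quotient complexes it is
$$\cap\,\mu\colon C^{3-*}(N)\to C_*(N,\partial N)=C_*(W,\iota_1N),$$
with coefficients twisted by $\sigma t^\phi$. This is a homology isomorphism by Poincaré–Lefschetz duality. The five lemma finishes the proof. ∎

We need (Q3) in the following form.

**Lemma 7.** *Let $W$ be any closed irreducible 3-manifold and let $0\ne\psi\in H^1(W;\mathbb Z)$. Let $K\supset D(\pi_1W)$ be a skew field, and twist by $g\mapsto gt^{\psi(g)}$. Then $H_i(W;\Lambda)=0$ for $i\neq1$, and $\dim_KH_1(W;\Lambda)=\|\psi\|_W$.*

*Proof.* Write $\psi=e\psi_0$ with $\psi_0$ onto and $e>0$. Put $\Gamma_0=\ker\psi$ and choose $u$ with $\psi_0(u)=1$. Form the skew Laurent polynomial ring $\Lambda_0=D(\Gamma_0)[u^{\pm1}]$, which is a principal ideal domain. Since $W$ is aspherical, Shapiro's lemma shows that $H_i(W;\Lambda_0)$ has dimension $b_i^{(2)}(\Gamma_0)$ over $D(\Gamma_0)$. This dimension is finite by (Q3).

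Embed $\Lambda_0$ in $\Lambda$ by $u\mapsto ut^e$. Then $\Lambda$ is torsion-free, hence flat, over $\Lambda_0$. The embedding multiplies degrees by $e$. Decomposing into cyclic modules gives
$$\dim_KH_i(W;\Lambda)=e\,b_i^{(2)}(\Gamma_0).$$

The group $\Gamma_0$ is non-trivial. By (†), $H_0=H^0=0$ and $H^1$ is torsion-free. By Poincaré duality, $H_3=0$ and $H_2\cong H^1$. As $H_2$ is finite-dimensional, it vanishes. Now apply (Q3). ∎

## 6. Proofs of the results

### Theorem A

**Step 1: reduction to pieces.** Cut $N$ along finitely many disjoint spheres and discs, and cap off all boundary spheres. We can arrange that each resulting piece $N_a$ is closed and irreducible, or satisfies (I). Then $G$ is the free product of the groups $G_a=\pi_1N_a$ and a free group. Put $\phi_a=\phi|_{G_a}$. We have
$$\|\phi\|_N=\sum_a\|\phi_a\|_{N_a}.\tag{9}$$
Indeed, a surface in $N$ can be surgered off the spheres and discs along innermost circles and outermost arcs. This preserves its class and does not increase $\chi_-$. Capping off does not increase $\chi_-$ either. Conversely, take minimizing surfaces in the pieces and move them off the caps and the gluing discs. Adding parallel copies of the cutting spheres and discs gives a surface dual to $\phi$.

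The multipliers define a class $\zeta\in H_2(G;T)$, where $G$ acts on $T$ by conjugation. Choose a second presentation of $G$ that is a disjoint union of presentations of the free factors. Use aspherical presentations for the pieces satisfying (I), and no relators for the free group. Represent $\zeta$ by a $T$-valued cycle in this presentation.

By Lemmas 2 and 3(a), we may compute with the resulting Hessian. It is block diagonal, with one block for each factor. The block of the free group is zero. If $\phi_a=0$, the block of $G_a$ does not involve $t$, so its cokernel is free. By (9), it remains to prove
$$\lambda(E(N_a))=2\|\phi_a\|_{N_a}\quad\text{over }U,\text{ whenever }\phi_a\ne0.\tag{10}$$
In this case $N_a$ is aspherical. The group $G_a$ is non-cyclic and embeds in $\bar G$. So (†) applies.

**Step 2: closed pieces.** By Lemma 7 and Poincaré duality, $H_0(C_*)=H^1(C^*)=0$. Both $H_1(C_*)$ and $H^2(C^*)$ have dimension $\|\phi_a\|_{N_a}$. The sequence (4) gives (10).

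**Step 3: a specialization for a piece with boundary.** Let $W$ be the double of $N_a$. Let $\Gamma$ be obtained from $\bar G$ by replacing the free factor $G_a$ with $\pi_1W$. This is a torsion-free 3-manifold group, and it contains $\bar G$ via $\iota_1$.

Let $\tau$ be the involution of $\Gamma$ that swaps the two halves of $W$ and fixes the other factors. Let $K$ be the skew field of fractions of the skew polynomial ring $D(\Gamma)[s]$, where $s^{-1}ys=\tau(y)$ for $y\in D(\Gamma)$. Note that $D\subset K$.

Apply Proposition 6 to the inclusion $\pi_1W\to K^\times$. By Lemmas 5 and 7, we get a datum $(\rho,\sigma,z)$ on $G_a$ whose complex is torsion, of degree at least $2\|\phi_a\|_{N_a}$.

Here $\rho$ is the inclusion and $\sigma=s^{-1}\rho s$. So $sz$ is a cycle for the conjugation action of $G_a$ on $K$. The substitution $\xi\mapsto\xi s^{-1}$ identifies the complexes of $(\rho,\sigma,z)$ and $(\rho,\rho,sz)$.

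The group $H_2(G;K)$ is the direct sum of the second homology groups of the free factors. Regard $[sz]$ as an element of it, and represent this element by a cycle in the *original* presentation. The coefficients of that cycle satisfy (1). They therefore define a homomorphism
$$\beta\colon T\to K,$$
extending $D\subset K$, with $\beta_*\zeta=[sz]$.

**Step 4: conclusion.** Choose a generator $x_i$ of $G_a$ with $\phi(x_i)\ne0$. Let $A$ be the block of $G_a$ from Step 1, with the row and column of $x_i$ deleted. It is a matrix over $T[t^{\pm1}]$.

By Step 3 and Lemmas 2 and 3(b), $\beta(A)$ is nonsingular, and
$$\deg\det\beta(A)\ge2\|\phi_a\|_{N_a}+2|\phi(x_i)|.$$
By Lemma 1(c), the same holds for $A$ over $U$. So, over $U$, the complex $E=E(N_a)$ is torsion and $\deg E\ge2\|\phi_a\|_{N_a}$. Proposition 4(b) gives equality.

Finally, compute $E$ on the aspherical presentation complex of $G_a$. By (†), $E_1\to E_0$ is onto and $E_3\to E_2$ is split injective. Thus $H_0(E)=H_3(E)=0$. Also $H_2(E)$ is torsion-free, and hence zero. Therefore $\lambda(E)=\deg E$, which proves (10). ∎

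### Theorem B

Step 4 and Lemmas 2 and 3(b) show that, whenever $\phi(x_i)\neq0$, the matrix $\mathcal H_i^\phi$ is nonsingular and
$$\deg\det\mathcal H_i^\phi=2\|\phi\|_N+2|\phi(x_i)|.\tag{11}$$
A non-zero vector over $U[B]$ in the kernel of $\mathcal H_i^B$ would stay non-zero under $b\mapsto t^{\phi(b)}$ for generic $\phi$. So $\mathcal H_i^B$ is nonsingular.

For real $\phi$, put
$$\omega(\phi)=\max_{\mathcal P(f_1)}\phi-\max_{\mathcal P(f_2)}\phi.$$
The function $f\mapsto\max_{\mathcal P(f)}\phi$ is additive on products. Hence $\omega$ does not depend on the representative of the determinant.

Using the Ore condition, triangularize $\mathcal H_i^B$ by elementary row operations and by multiplying rows by non-zero elements of $U[B]$. Only finitely many multiplying factors and diagonal entries occur. For integral $\phi$ outside finitely many hyperplanes, none of their terms cancel under $b\mapsto t^{\phi(b)}$. For such $\phi$, (11) gives
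$$\omega(\phi)+\omega(-\phi)=2\|\phi\|_N+2|\phi(x_i)|.$$
By homogeneity and continuity this holds for all real $\phi$.

The involution of $D$ extends to $T$ by $z_j^*=z_j$, since this fixes the relations (1). It extends to $U$, because conjugate transposition preserves full matrices. Extend it to $U[B]$ by $b^*=b^{-1}$. The definition of the Hessian gives $(\mathcal H_i^B)^*=-\mathcal H_i^B$, so $\omega(\phi)=\omega(-\phi)$.

Thus $\omega(\phi)=\|\phi\|_N+|\phi(x_i)|$. This is the support function of $2\mathcal M_N+[-x_i,x_i]$. ∎

### Theorem C

The inequality follows from Lemmas 2 and 3(b) and Proposition 4(b).

If $\|\phi\|_N>0$, apply (Q4) to the double. Proposition 6 and Lemma 5 give a datum with finite images whose complex is torsion and satisfies $\deg E(N)\ge2k\|\phi\|_N$. Represent its homology class by a cycle in the given presentation. Lemma 3(b) then gives equality. ∎

### Corollary D

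Part (1) is immediate from Theorem A, whose right side depends only on the presentation and $\phi$.

For (2), compress a norm-minimizing surface until its components are $\pi_1$-injective. This gives a splitting dual to $\phi$ with $\sum b_1^{(2)}(G_e)=\|\phi\|_N$.

Conversely, take any splitting dual to $\phi$. Its edge and vertex groups are finitely generated. Finitely generated subgroups of 3-manifold groups are finitely presented [Sc]. Using mapping cylinders, we can therefore realize the splitting by a complex $Y$ as in Proposition 4(a). Theorem A and Lemmas 2 and 3(a) give
$$2\|\phi\|_N=\lambda(E(Y))\le\sum_e\big(\dim_UH_1(G_e;U)+\dim_UH^1(G_e;U)\big).$$
By (Q1), the homology term is $b_1^{(2)}(G_e)$. So is the cohomology term, since conjugate transposition over $D$ preserves rank. ∎

### Corollary E

We use that fundamental groups of compact 3-manifolds are good in the sense of Serre (see [AFW]). That is, $H^*(\widehat G;A)\to H^*(G;A)$ is an isomorphism for every finite module $A$.

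By symmetry it suffices to prove $\|\phi'\|_{N'}\le\|\phi\|_N$, and we may assume $\|\phi'\|_{N'}>0$. By (Q4), Lemma 5 and Proposition 6, there is a datum on $N'$ over a finite field $K$ whose complex $E'$ is torsion, with $\deg E'\ge2k\|\phi'\|_{N'}$.

The profinite isomorphism identifies the finite modules of the two groups. By goodness it identifies their cohomology groups and cup products. By duality over $K$, it identifies their homology groups and cap products. So the datum transfers to a datum on $N$, with complex $E$.

Put $\Lambda_l=\Lambda/(t^l-1)$. The hypothesis on kernels says that the permutation modules $\Lambda_l$ defined by $\phi$ and $\phi'$ correspond. By the long exact sequence of the cone, $E\otimes\Lambda_l$ and $E'\otimes\Lambda_l$ have homology of the same dimensions.

For all sufficiently divisible $l$, the element $t^l-1$ kills the finite modules $\operatorname{Tors}H_i(E)$. The universal coefficient theorem then gives
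$$\dim H_i(E\otimes\Lambda_l)=l\operatorname{rank}H_i(E)+\dim\operatorname{Tors}H_i(E)+\dim\operatorname{Tors}H_{i-1}(E).$$
The same holds for $E'$. Letting $l$ grow shows that $E$ is torsion. Induction on $i$ then gives $\dim H_i(E)=\dim H_i(E')$. By Proposition 4(b),
$$2k\|\phi'\|_{N'}\le\deg E'=\deg E\le2k\|\phi\|_N.\qquad∎$$

## 7. An example with boundary of genus two

Let $\Sigma$ be a pair of pants. Attach a solid torus to each annulus of $\partial\Sigma\times[0,1]\subset\Sigma\times[0,1]$, so that the $i$-th annulus winds $a_i\ge2$ times around its solid torus. The resulting book of $I$-bundles $N$ satisfies (I) and has boundary of genus two. Its group is
$$\langle x_1,x_2,x_3\mid x_1^{a_1}x_2^{a_2}x_3^{a_3}\rangle.$$

Take $\sigma$ trivial, $\rho(x_i)=\zeta_i=\exp(2\pi\sqrt{-1}/a_i)$ and $z=1$. Condition (1) holds because $\sum_{p=0}^{a_i-1}\zeta_i^p=0$.

Suppose all $\phi(x_i)\neq0$. Put $t_i=t^{\phi(x_i)}$, $w_i=t_i^{a_i}$ and $u_i=w_1\cdots w_{i-1}$. Note that $w_1w_2w_3=1$. Summing geometric series gives
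$$J_i=u_i\frac{w_i-1}{\zeta_it_i-1},\qquad J_i^*=u_i^{-1}\frac{w_i^{-1}-1}{t_i^{-1}-1},$$
$$h_{ii}=J_i^*J_i\,\frac{w_i+1}{w_i-1},\qquad h_{ii'}=\operatorname{sgn}(i'-i)J_i^*J_{i'}\quad(i\ne i').$$
Therefore
$$\det\mathcal H_3^\phi=J_1^*J_1J_2^*J_2\cdot\frac{2(w_1w_2-1)}{(w_1-1)(w_2-1)}.$$
Its degree is $2|\phi(x_3)|+\sum_i(a_i-2)|\phi(x_i)|$. So Theorem C gives the inequality $\ge$ in
$$\|\phi\|_N=\tfrac12\sum_{i=1}^3(a_i-2)|\phi(x_i)|.$$
For the reverse inequality, take $|\phi(x_i)|$ meridian discs in the $i$-th solid torus. Join them by $\frac12\sum a_i|\phi(x_i)|$ vertical bands in $\Sigma\times[0,1]$. This surface is dual to $\phi$ and has the stated complexity. The formula extends to all $\phi$ by continuity.

Now let all $a_i=3$ and $\phi=(1,-1,0)$, so that $\|\phi\|_N=1$. Over $D[t^{\pm1}]$, the Fox derivative with respect to $x_3$ is a non-zero constant, hence a unit. The cokernel of the Jacobian is therefore free, and the first-order $L^2$ Alexander module has no torsion. In this example the norm is detected only after adding the second-order block $h$.
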